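\documentclass[11pt,oneside,reqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[authoryear]{natbib}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vac}{\varnothing}
\newcommand{\Op}{O_{\prec}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\cum}{cum}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

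\title{The volume of the metric polytope and\\ normal approximation for random metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}
The metric polytope is the set of all metrics on $n$ labeled points with diameter at most $2$. Kozma, Meyerovitch, Peled and Samotij showed that its volume is $\exp(\Theta(n^{3/2}))$, and finding its asymptotics has remained open. We obtain the volume up to a factor $1+o(1)$ by proving that its logarithm has a complete asymptotic expansion in powers of $n^{-1/2}$. The coefficient of $n^{3/2}$ is given by a pair of integral equations, and the coefficient of $n$ involves a Fredholm determinant. We also prove a central limit theorem, with an explicit variance, for the distances of a uniformly random metric that lie within $O(n^{-1/2})$ of $1$ or $2$. The proofs rest on a recursion for centered moments of an exponential family with forbidden triangles. Convexity of the polytope replaces the usual assumption of weak interaction.

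\section{Introduction}

The metrics on a finite set form a convex cone. One way to ask what a typical finite metric space looks like is to bound the diameter and sample from Lebesgue measure. We use the normalization of \citet{KMPS}.

Let $\I$ be the set of unordered pairs from $[n]=\{1,\dots,n\}$, and let $N=\binom n2$. The \emph{metric polytope} is
\begin{equation}\label{eq:Mn}
\M_n=\big\{d\in[0,2]^{\I}:\ d_{ab}\le d_{aw}+d_{bw}\ \text{for all distinct } a,b,w\big\}.
\end{equation}
It contains the cube $[1,2]^\I$, so $1\le\Vol(\M_n)\le 2^N$.

\citet{Mascioni} computed the volume for $n=4$. \citet{BW} used hypergraph containers to show that $\Vol(\M_n)\le\exp(n^{11/6+o(1)})$, and \citet{MT} described typical metrics with integer distances in a fixed range. By entropy methods and the local lemma, \citet[Theorem~1.2]{KMPS} proved that
\begin{equation}\label{eq:KMPS}
\big(\tfrac16-o(1)\big)n^{3/2}\le\log\Vol(\M_n)\le Cn^{3/2}.
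\end{equation}
They also showed that, with high probability, all distances of a uniform point of $\M_n$ exceed $1-n^{-c}$ for some $c>0$. To our knowledge, \eqref{eq:KMPS} is the best estimate in the literature. It does not identify the leading constant, and it gives no information on fluctuations.

The exponent $3/2$ comes from a competition in two layers of width $n^{-1/2}$. Allowing distances slightly below $1$ gains volume, but two distances near $1$ may then conflict with a third near $2$. The pairs in these layers form a graph of density $n^{-1/2}$, in which each pair is the base of about a constant number of paths of length two. This is also the critical density for the probability that $G(n,p)$ is triangle-free. For that problem and its generalizations, the leading term of the logarithm was obtained by \citet{JPPS1,JPPS2} in a range of parameters, using fixed point equations, and by \citet{KP} across the phase transition.

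In this paper, we show that there are constants $\kappa_0,\dots,\kappa_3$ such that
\begin{equation}\label{eq:intro}
\Vol(\M_n)=\big(1+O(n^{-1/2})\big)\exp\big(\kappa_0n^{3/2}+\kappa_1n+\kappa_2n^{1/2}+\kappa_3\big).
\end{equation}
The expansion continues to all orders, and we give formulas for $\kappa_0$ and $\kappa_1$ (cf.\ Theorem~\ref{thm:vol}). We also prove a central limit theorem (CLT) for statistics of the two layers (cf.\ Theorem~\ref{thm:clt}). In particular, the number of distances below $1$ is asymptotically normal (cf.\ Corollary~\ref{cor:short}).

The proof has three parts. First, we show that a random metric nearly solves a system of mean-field equations, as \citet{CD} did for dense graphs with a triangle interaction. Convexity then selects one solution. Second, we expand the Kirkwood--Salsburg equations (see \citealp{Ruelle}) around this solution. We center the edge variables at the fixed point and solve for the linear term that reappears, a technique used by \citet{FLSZ} for exponential random graphs. Iterating gives all orders, as with the loop equations of random matrix theory \citep{BG}. Third, we identify the coefficients by analytic continuation from the Mayer series.

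In Section~\ref{sec:trunc}, we state the expansion for a truncated model. In Section~\ref{sec:main}, we state the results for the metric polytope. The remaining sections contain the proofs.

\section{Expansions for a truncated model}\label{sec:trunc}

Write $\delta=n^{-1/2}$ and $\ell=\log n$. Let $S=\{-,+\}\times[0,1]$. For a parameter $\theta\ge0$, let $ds$ denote $2\theta$ times Lebesgue measure on each copy of $[0,1]$, so that $S$ has mass $4\theta$. For three states $(\pm,u)$, $(\pm,u')$, $(\pm,u'')$, set $\chi=1$ if exactly one sign is $+$ and $u+u'+u''<1$, and $\chi=0$ otherwise. We also set $\chi=0$ if any argument is the extra symbol $\vac$.

A configuration is an element $\omega\in(S\cup\{\vac\})^\I$. The pair $e$ is \emph{vacant} if $\omega_e=\vac$ and \emph{occupied} otherwise. We call $\omega$ \emph{admissible} if $\chi(\omega_{ab},\omega_{aw},\omega_{bw})=0$ for every triangle. Give each vacant pair weight $1$ and each occupied pair weight $\delta\,ds$. Let $Z_n(\theta)$ be the total weight of the admissible configurations, and let $\P$ be the resulting probability measure.

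This model is an exact description of a truncated polytope. Put
\[
t=\frac{\theta\delta}{1+3\theta\delta}<\frac13,\qquad \M_n(t)=\M_n\cap[1-t,2]^\I .
\]
Encode a distance $1-t+2tu$ by $(-,u)$, a distance $2-2tu$ by $(+,u)$, and any distance in $(1+t,2-2t)$ by $\vac$. In $[1-t,2]^\I$, the inequality $d_{ab}\le d_{aw}+d_{bw}$ can fail only if $d_{ab}>2-2t$ and $d_{aw},d_{bw}<1+t$. It then fails exactly when $\chi=1$. Since $2t/(1-3t)=2\theta\delta$, the encoding of a uniform point of $\M_n(t)$ has law $\P$, and
\begin{equation}\label{eq:VZ}
\Vol(\M_n(t))=(1+3\theta\delta)^{-N}Z_n(\theta).
\end{equation}

The mean-field equation of the model is
\begin{equation}\label{eq:mf}
\rho(s)=e^{-\Lambda(s)},\qquad \Lambda(s)=\iint\chi(s,s',s'')\rho(s')\rho(s'')\,ds'ds''.
\end{equation}
Define the \emph{height} of $(-,u)$ to be $\theta(2u-1)$ and that of $(+,u)$ to be $2\theta u$. Then $ds$ is Lebesgue measure in the height, and $\rho$ becomes a pair of functions, $\rho^-$ on $[-\theta,\theta]$ and $\rho^+$ on $[0,2\theta]$. Equation \eqref{eq:mf} reads
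\begin{equation}\label{eq:mf2}
\begin{aligned}
\rho^-(x)&=\exp\Big(-2\iint_{x+y+z<0}\rho^-(y)\rho^+(z)\,dy\,dz\Big),\\
\rho^+(z)&=\exp\Big(-\iint_{x+y+z<0}\rho^-(x)\rho^-(y)\,dx\,dy\Big).
\end{aligned}
\end{equation}
Let
\begin{equation}\label{eq:T}
\Gamma(s,s')=\int\chi(s,s',s'')\rho(s'')\,ds'',\qquad T\varphi(s)=\int\Gamma(s,s')\rho(s')\varphi(s')\,ds'.
\end{equation}
The operator $T$ is self-adjoint on $L^2(\rho\,ds)$, whose inner product we denote by $\langle\cdot,\cdot\rangle$. The next lemma is proved in Section~\ref{sec:profile}.

\begin{lemma}\label{lem:profile}
For every $\theta\ge0$, equation \eqref{eq:mf} has a unique bounded solution $\rho=\rho_\theta$. The map $\theta\mapsto\rho_\theta$ is real analytic from $[0,\infty)$ to $C(S)$. There are absolute constants $c,C>0$ such that the following hold.
\begin{itemize}
\item[(i)] $\rho^-(x)\le e^{-cx^2}$ for $x\le0$, and $\int\rho\,ds=3\theta+\theta\rho^-(-\theta)$.
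\item[(ii)] $I+2T\ge c(1+\theta)^{-C}$ on $L^2(\rho\,ds)$. On bounded functions, $(I+T)^{-1}$ and $(I+2T)^{-1}$ have norm at most $C(1+\theta)^C$.
\item[(iii)] As $\theta\to\infty$, the functions $\rho^-_\theta$ and $\rho^+_\theta$ converge pointwise to a solution $\rho_\infty$ of \eqref{eq:mf2} on $\R$ and $[0,\infty)$. The kernels $\sqrt{\rho(s)}\,\Gamma(s,s')\sqrt{\rho(s')}$, written in heights and extended by zero, converge in Hilbert--Schmidt norm. The limiting operator satisfies $I+2T_\infty\ge c$.
\end{itemize}
\end{lemma}

We work in the range $0\le\theta\le A\sqrt\ell$, where $A$ is fixed but arbitrary. Constants may depend on $A$ and on other fixed parameters, but not on $n$, $\theta$ or any states. We write $X\prec Y$ or $X=\Op(Y)$ if $|X|\le\ell^CY$ for large $n$. A quantity $X_n(\theta)$ \emph{has an expansion to order $\gamma$} if, for every $A$,
\begin{equation}\label{eq:defexp}
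X_n(\theta)=\sum_{0\le j<2\gamma}a_j(\theta)\delta^j+\Op(n^{-\gamma}),
\end{equation}
where each $a_j$ is real analytic on $[0,\infty)$ and bounded by a polynomial in $\theta$. If $X_n$ also depends on states, these requirements are understood in the supremum norm. The coefficients are unique, as one sees by fixing $\theta$. We say that $X_n$ \emph{has an expansion} if it has one to every order.

Let $\cum_k$ denote the $k$th cumulant. Let $\det_3(I+T)=\prod_i(1+\lambda_i)e^{-\lambda_i+\lambda_i^2/2}$, where the $\lambda_i$ are the eigenvalues of $T$ (see \citealp[Chapter~9]{Simon}). Finally, with indices in $\{1,2,3,4\}$, let
\begin{equation}\label{eq:K4}
\mathcal J_\theta=\int_{S^6}\prod_{a<b<c}\chi(s_{ab},s_{ac},s_{bc})\prod_{a<b}\rho(s_{ab})\,ds_{ab}.
\end{equation}

\begin{theorem}\label{thm:trunc}
(a) The quantity $n^{-3/2}\log Z_n(\theta)$ has an expansion. Its first two coefficients are
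\begin{align}
a_0(\theta)&=\frac12\int\rho+\frac13\iiint\chi\,\rho\rho\rho,\label{eq:a0}\\
a_1(\theta)&=-\frac14\Big(\int\rho\Big)^2-\frac12\log{\det}_3(I+T)+\frac1{24}\mathcal J_\theta.\label{eq:a1}
\end{align}
(b) Let $f:S\to[-1,1]$ be measurable, put $f(\vac)=0$, and let $W=\sum_ef(\omega_e)$. For each $k\ge1$, the quantity $n^{-3/2}\cum_k(W)$ has an expansion, with bounds uniform in $f$. The leading coefficient is $\frac12\int f\rho$ for $k=1$ and $\frac12\langle f,(I+2T)^{-1}f\rangle$ for $k=2$.

\noindent(c) We have $\P(\omega_e\in ds)=\delta\varrho(s)\,ds$, where $\varrho(s)\prec\rho(s)+n^{-K}$ for every fixed $K$.
\end{theorem}

Theorem~\ref{thm:trunc} is proved in Section~\ref{sec:prooftrunc}.

\begin{remark}
The theorem does not require $\theta$ to be small. This is essential, because the truncation becomes negligible only when $\theta$ is a large multiple of $\sqrt{\log n}$. We use the Mayer series only as a formal power series at $\theta=0$.
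\end{remark}

\section{Volume and normal approximation for the metric polytope}\label{sec:main}

Let $\rho_\infty$ and $T_\infty$ be as in Lemma~\ref{lem:profile}(iii). Let $\mathcal J_\infty$ be the integral \eqref{eq:K4}, written in heights, with $\rho_\infty$ in place of $\rho$. The two theorems below are our main results. They are proved in Section~\ref{sec:proofmain}.

\begin{theorem}\label{thm:vol}
There are real constants $\kappa_0,\kappa_1,\dots$ such that, for every $K\ge0$,
\begin{equation}\label{eq:vol}
\log\Vol(\M_n)=\sum_{j=0}^K\kappa_j\,n^{(3-j)/2}+O\big(n^{(2-K)/2}\big).
\end{equation}
In particular, \eqref{eq:intro} holds. Moreover,
\begin{equation}\label{eq:kappa}
\kappa_0=-\int_0^\infty\rho_\infty^+\log\rho_\infty^+\,dz\ \ge\ \frac{\sqrt\pi}{8}>\frac16,\qquad
\kappa_1=-\frac12\log{\det}_3(I+T_\infty)+\frac1{24}\mathcal J_\infty .
\end{equation}
\end{theorem}

Now let $d$ be uniform on $\M_n$. Let $f=(f^-,f^+)$ be a pair of bounded measurable functions on $\R$ and $[0,\infty)$. Assume that both vanish for all large positive arguments and that $f$ is not zero almost everywhere. Define
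\begin{equation}\label{eq:W}
W_n=\sum_{e\in\I}\Big\{f^-\big(\sqrt n(d_e-1)\big)+f^+\big(\sqrt n(2-d_e)\big)\Big\},\qquad
\sigma_f^2=\frac12\big\langle f,(I+2T_\infty)^{-1}f\big\rangle,
\end{equation}
where the inner product is that of $L^2(\rho_\infty)$. By Lemma~\ref{lem:profile}, $0<\sigma_f^2<\infty$. Let $Y_n=\#\{e:d_e<1\}$.

\begin{theorem}\label{thm:clt}
As $n\to\infty$, we have $n^{-3/2}\Var(W_n)\to\sigma_f^2$ and
\begin{equation}\label{eq:clt}
\frac{W_n-\E W_n}{n^{3/4}}\ \Longrightarrow\ N(0,\sigma_f^2).
\end{equation}
Moreover, $\E Y_n$ has an expansion of the form \eqref{eq:vol}, with constants $m_0,m_1,\dots$ in place of $\kappa_0,\kappa_1,\dots$, and $m_0=\frac12\int_{-\infty}^0\rho_\infty^-$.
\end{theorem}

\begin{remark}
Two questions remain.

1. Each $\kappa_j$ is the limit, as $\theta\to\infty$, of a quantity computed by a finite recursion (cf.\ the proof of Lemma~\ref{lem:moments}). We give closed formulas only for $\kappa_0$ and $\kappa_1$, and we have not evaluated them numerically.

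2. We prove \eqref{eq:clt} by bounding each cumulant, and we obtain no rate of convergence. We expect the rate $n^{-3/4}$ in the Kolmogorov distance.
\end{remark}

\begin{corollary}[CLT for the number of short distances]\label{cor:short}
Let $f^-=\one_{(-\infty,0)}$ and $f^+=0$. Then
\[
\frac{Y_n-m_0n^{3/2}-m_1n}{n^{3/4}}\ \Longrightarrow\ N(0,\sigma_f^2).
\]
\end{corollary}
\begin{proof}
For this $f$ we have $W_n=Y_n$. By Theorem~\ref{thm:clt}, $\E Y_n=m_0n^{3/2}+m_1n+O(n^{1/2})$. The error is $o(n^{3/4})$, so \eqref{eq:clt} gives the claim.
\end{proof}

\section{Proof of Theorem \ref{thm:trunc}}\label{sec:prooftrunc}

An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(n^{-K})$ for every $K$, uniformly in $\theta\le A\sqrt\ell$ and in the vertices and states involved. The words adjacent and neighbor refer to the graph of occupied pairs. Given all other pairs, a pair is occupied with probability at most $p:=4\theta\delta$. Hence this graph is stochastically dominated by $G(n,p)$.

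For $e=ab$, define
\[
r_e(s)=\prod_{w\ne a,b}\big(1-\chi(s,\omega_{aw},\omega_{bw})\big),\qquad \tilde r_e(s)=r_e(s)-\rho(s).
\]
Thus $r_e(s)$ is the indicator that the state $s$ is available at $e$, and $|\tilde r_e|\le1$. For $U\subset[n]$, let $\one_U$ be the indicator that all pairs inside $U$ are vacant.

Let $U\subset U'$, and let $B$ be the set of pairs inside $U'$ but not inside $U$. For bounded $F$,
\begin{equation}\label{eq:basic}
\E[\one_UF(\omega)]=\sum_{J\subset B}\delta^{|J|}\int_{S^J}\one\{\xi\text{ admissible}\}\;\E\Big[\one_{U'}F(\omega+\xi)\prod_{e\in J}r_e(\xi_e)\Big]\,d\xi .
\end{equation}
Here $\xi$ occupies exactly the pairs in $J$, and $\omega+\xi$ is $\omega$ with these pairs filled in. The identity holds because a triangle with two pairs inside $U'$ lies entirely inside $U'$. In particular, $\varrho(s)=\E[\one_{\{a,b\}}r_{ab}(s)]$.

For a graph $H$ whose edges lie inside $U$, and states $(s_e)_{e\in H}$, define the centered moment
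\begin{equation}\label{eq:mu}
\mu(U,H)=\E\Big[\one_U\prod_{e\in H}\tilde r_e(s_e)\Big].
\end{equation}
Put $\eta=n^{-1/21}$. We need two lemmas, the first of which is used to prove the second.

\begin{lemma}\label{lem:local}
Fix $k\ge1$. For distinct vertices $v_1,\dots,v_k$ and any states $s_1,\dots,s_k$, w.o.p.
\[
\Big|\frac1n\sum_{w\notin\{v_1,\dots,v_k\}}\ \prod_{i=1}^k\tilde r_{v_iw}(s_i)\Big|\le C\eta .
\]
\end{lemma}

\begin{lemma}\label{lem:moments}
For all fixed $U$ and $H$, the moment $\mu(U,H)$ has an expansion. Moreover, Theorem~\ref{thm:trunc}(c) holds.
\end{lemma}

We first deduce the theorem and then prove the lemmas.

\begin{proof}[Proof of Theorem \ref{thm:trunc}]
\textbf{Step 1: Existence of expansions.}
By Lemma~\ref{lem:moments}, $\varrho$ has an expansion. We have
\begin{equation}\label{eq:dZ}
\partial_\theta\log Z_n(\theta)=N\delta\,\theta^{-1}\int\varrho\,ds,
\end{equation}
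and the measure $\theta^{-1}ds$ does not depend on $\theta$. Integrating from $0$ shows that $n^{-3/2}\log Z_n$ has an expansion.

Next, group the terms of $\E W^k$ by the isomorphism type of the $k$ pairs involved. The number of terms of each type is a polynomial in $n$ of degree at most $2k$. Apply \eqref{eq:basic} with $U=\emptyset$ and write $r=\rho+\tilde r$. Each term becomes a finite sum of integrals of moments \eqref{eq:mu}. Hence $n^{-2k}\cum_k(W)$ has an expansion, uniformly in $f$. It remains to show that the powers of $n$ above $n^{3/2}$ cancel and to identify the stated coefficients.

\step{Step 2: Reduction to Taylor coefficients.}
Let $G_n(\theta)$ be $\cum_k(W)$, or $\log Z_n(\theta)$ with $k=1$. Write its expansion as $\sum_{j\ge-4k}c_j(\theta)\delta^j$. For complex $|\theta|\le n^{-2}$ and large $n$,
\[
|Z_n(\theta)-1|\le(1+4|\theta|\delta)^N-1\le\tfrac12 .
\]
So $G_n$ is analytic in this disc and is $O(n^{2k})$ there.

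Fix $m$. Take the $m$th forward difference quotient at $0$ with step $n^{-b}$, where $b=2k+2m+3$. By Cauchy's estimates, this quotient is $G_n^{(m)}(0)+o(1)$. Now insert the expansion to order $\gamma=mb+1$. The remainder contributes $o(1)$, and we obtain
\begin{equation}\label{eq:taylor}
G_n^{(m)}(0)=\sum_{j\le0}c_j^{(m)}(0)\delta^j+o(1).
\end{equation}
Each $c_j$ is analytic on $[0,\infty)$. For $j\le0$ it is therefore determined by the Taylor coefficients of $G_n$ at $0$.

\step{Step 3: The leading order.}
Let $Z_n(\theta,\tau)$ be the partition function with $ds$ replaced by $e^{\tau f(s)}ds$. Then $\cum_k(W)=\partial_\tau^k\log Z_n(\theta,\tau)|_{\tau=0}$, and
\[
Z_n(\theta,\tau)=\sum_m\frac{\delta^m}{m!}\sum_{e_1,\dots,e_m}\int\prod_{i<j}\big(1-\one_{e_i=e_j}\big)\prod_{i<j<l}\big(1-\one_{\{e_i,e_j,e_l\}\text{ a triangle}}\,\chi(s_i,s_j,s_l)\big)\prod_ie^{\tau f(s_i)}ds_i .
\]
Expand the products as a sum over hypergraphs on $m$ points, with hyperedges of sizes two and three. By the exponential formula, $\log Z_n$ is, as a power series in $\theta$, the same sum restricted to connected hypergraphs. The terms with $m$ points give the coefficient of $\theta^m$.

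Suppose that a connected term involves $v$ vertices and $h$ distinct pairs. Unless $h=1$, its triangles cover these pairs and can be ordered so that each shares a pair with an earlier one. A triangle that adds a vertex adds exactly two pairs. Hence $m\ge h\ge2v-3$. Summing over the positions of the vertices gives a factor
\[
n(n-1)\cdots(n-v+1)\,\delta^m=\delta^{m-2v}(1+O(\delta^2)).
\]
By \eqref{eq:taylor}, it follows that $c_j\equiv0$ for $j<-3$.

The terms of order $\delta^{-3}$ have $m=h=2v-3$. They correspond to \emph{2-trees}, the graphs built from one edge by repeatedly joining a new vertex to both ends of an existing edge. Every triangle of the 2-tree carries a factor $-\chi$. Let $\rho^\tau(s)$ be the generating series of 2-trees rooted at an ordered edge with state $s$. Decomposing at the triangles that contain the root gives
\[
\rho^\tau(s)=\exp\Big(-\iint\chi(s,s',s'')\,e^{\tau f(s')+\tau f(s'')}\rho^\tau(s')\rho^\tau(s'')\,ds'ds''\Big).
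\]
This equation has a unique formal solution, so $\rho^0$ is the Taylor series of $\rho_\theta$.

Differentiating in $\tau$ marks an edge. So the $\tau$-derivative of the sum over 2-trees is $\frac12\int fe^{\tau f}\rho^\tau$. At $\tau=0$, the last display gives $f+\partial_\tau\log\rho^\tau=(I+2T)^{-1}f$. This proves (b).

In a 2-tree, the number of edges exceeds twice the number of triangles by one. At $\tau=0$, the sum with a marked edge is $\frac12\int\rho$, and the sum with a marked triangle is $-\frac16\iiint\chi\rho\rho\rho$. This proves \eqref{eq:a0}.

\step{Step 4: The second order.}
Take $\tau=0$. The terms of order $\delta^{-2}$ have $m=2v-2$, and there are two cases.

If $h=2v-3$, the pairs form a 2-tree and one pair carries two points. Suppose that some triangle is attached to both points. Then the hypergraph is connected with or without the hyperedge joining them, and these two terms cancel. Otherwise that hyperedge is present, with weight $-1$, and each point carries its own rooted 2-tree. The total contribution is $\frac12\cdot(-\frac12)(\int\rho)^2$.

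If $h=2v-2$, then exactly one triangle adds a single pair $ac$ and no vertex. It closes a path $a,b,c$ in the 2-tree built so far. In a 2-tree, the neighbors of $b$ span a tree. So we obtain a wheel with hub $b$ and $k\ge3$ spokes, with a rooted 2-tree attached to each of its edges. The graph has a further triangle only if $k=3$, namely the rim. The terms that use the rim have a $K_4$ with all four triangles as their core, and they contribute $\mathcal J_\theta/24$. The others contribute
\[
\sum_{k\ge3}\frac{(-1)^k}{2k}\tr T^k=-\frac12\log{\det}_3(I+T).
\]
By Lemma~\ref{lem:profile}, the right-hand side of \eqref{eq:a1} is analytic on $[0,\infty)$. It has the same Taylor series as $a_1$, which proves \eqref{eq:a1}.
\end{proof}

For Lemma~\ref{lem:local} we need the fact that a convex body has no narrow bottleneck. Stronger results of this kind are known for coordinate hit-and-run \citep{NS,LV}. The following weak form has a short proof.

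\begin{lemma}\label{lem:convex}
Let $d$ be uniform on a convex set $\mathcal C$ with $[1,2]^\I\subset\mathcal C\subset[0,2]^\I$. Let $F:\mathcal C\to[0,1]$ be measurable, and put $\varepsilon=\max_e\E\Var(F\mid(d_{e'})_{e'\ne e})$. Then $\Var F\le13N^2\varepsilon^{1/3}$.
\end{lemma}
\begin{proof}
Normalize Lebesgue measure so that $\mathcal C$ has mass one. Let $y$ be parallel to a coordinate axis. Subtracting the mean of $F$ on each line parallel to $y$ gives
\[
\int_{\mathcal C\cap(\mathcal C-y)}(F(x+y)-F(x))^2dx\le4\varepsilon .
\]
For $0<h<1$, let $\mathcal C_h=(1-h)\mathcal C+h(1,\dots,1)$. This set has mass at least $1-Nh$, and $\mathcal C_h+[0,h]^\I\subset\mathcal C$. On $\mathcal C_h$, define $G(x)=\int_{[0,1]^\I}F(x+hy)\,dy$. Changing one coordinate at a time, we find that in $L^2(\mathcal C_h)$,
\[
\|G-F\|\le2N\sqrt\varepsilon,\qquad\|\partial_eG\|\le2\sqrt\varepsilon/h.
\]
On a convex set of diameter $D$, one has $\|G-\bar G\|\le(D/\pi)\|\nabla G\|$, where $\bar G$ is the mean \citep{PW,Bebendorf}. Here $D^2\le4N$, so $\Var F\le Nh+12N^2\varepsilon/h^2$. Take $h=\varepsilon^{1/3}$, or let $h\to0$ if $\varepsilon=0$.
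\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:local}]
Fix a partition of $[n]$ into parts of size between $n^{0.6}$ and $2n^{0.6}$. Call a configuration \emph{sparse} if each vertex has at most $\ell n^{0.1}$ neighbors in each part, and any two vertices have at most $\ell^2$ common neighbors. All degrees are then at most $\ell\sqrt n$. By domination and binomial tail bounds, $\omega$ is sparse w.o.p. Define
\[
\Lambda_{ab}(s)=\frac1n\sum_{u\ne a,b}\iint\chi(s,s',s'')\,r_{au}(s')\,r_{bu}(s'')\,ds'ds''.
\]

We will resample sets $B$ of pairs. Let $\omega^0$ be $\omega$ with $B$ made vacant, and let $r^0$ be the corresponding indicators. Let $\pi$ be the product law under which $e\in B$ has density $\delta r^0_e(s)/(1+\delta\int r_e^0)$ on $S$ and is vacant otherwise. Given $\omega^0$, the configuration on $B$ has law $\pi$ conditioned on having no violated triangle with at least two pairs in $B$. In both applications below, if $\omega^0$ is sparse, such a violation has $\pi$-probability $o(1)$. Events that hold w.o.p.\ under $\pi$ then hold w.o.p.\ under the conditional law.

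\step{Step 1: Sums over a star.}
We claim that w.o.p., if $aw$ is vacant, then
\begin{equation}\label{eq:star}
\delta\sum_{u\ne a,w}\int\chi(s,\omega_{au},s'')\,r_{uw}(s'')\,ds''=\Lambda_{aw}(s)+\Op(n^{-1/20}).
\end{equation}
For a part $D$, take $B=\{au:u\in D\setminus\{a,w\}\}$. A violation needs an occupied pair inside $D$, and there are $\Op(n^{0.7})$ of these. So its $\pi$-probability is $\Op(n^{0.7}p^2)=o(1)$.

Since $aw$ is vacant, $r_{uw}$ does not depend on the pairs in $B$. Under $\pi$, the summands with $u\in D$ are independent, bounded by $4\theta$, and nonzero with probability at most $p$. By Bernstein's inequality, their sum is w.o.p.
\[
\delta\sum_{u\in D\setminus\{a,w\}}\iint\chi(s,s',s'')\,r^0_{au}(s')\,r_{uw}(s'')\,ds'ds''+\Op(n^{0.05}).
\]
We have $r^0_{au}=r_{au}$ unless $u$ is adjacent to a neighbor of $a$ in $D$. This excludes at most $\ell^2n^{0.2}$ vertices of $D$, so we may replace $r^0$ by $r$. Multiplying by $\delta$ and summing over the at most $n^{0.4}$ parts proves \eqref{eq:star}.

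\step{Step 2: Approximate mean-field equations.}
We claim that w.o.p.
\begin{equation}\label{eq:approx}
\frac1n\sum_w\prod_{i=1}^kr_{v_iw}(s_i)=\frac1n\sum_w\prod_{i=1}^ke^{-\Lambda_{v_iw}(s_i)}+\Op(n^{-1/20}),
\end{equation}
where the sums are over $w\notin\{v_1,\dots,v_k\}$. Condition on all pairs that meet $\{v_1,\dots,v_k\}$. Let $\mathcal N$ be the set of other vertices adjacent to some $v_i$. In a sparse configuration, $|\mathcal N|\le k\ell\sqrt n$, and each vertex other than the $v_i$ has at most $k\ell^2$ neighbors in $\mathcal N$. The terms with $w\in\mathcal N$ are negligible. Split the remaining vertices into groups of size between $n^{0.1}$ and $2n^{0.1}$.

For a group $G$, let $B$ be the set of pairs between $G$ and $\mathcal N$. A violation has $\pi$-probability at most
\[
p^2\big(|G|\,|\mathcal N|\,k\ell^2+|G|^2|\mathcal N|\big)=o(1).
\]
Under $\pi$, the variables $X_w=\prod_ir_{v_iw}(s_i)$, $w\in G$, are independent. By Hoeffding's inequality, their average is w.o.p.\ within $\Op(n^{-1/20})$ of its mean.

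The mean of $X_w$ is a product over $u\in\mathcal N$ of factors in $[1-p,1]$. At most $k^2\ell^2$ vertices $u$ are adjacent to more than one $v_i$. Therefore
\[
-\log\E_\pi X_w=\sum_{i=1}^k\delta\sum_{u\in\mathcal N}\int\chi(s_i,\omega_{v_iu},s'')\,r^0_{uw}(s'')\,ds''+\Op(\delta).
\]
If $r^0_{uw}\ne r_{uw}$, then $u$ is adjacent to a vertex of $G$ or to a neighbor of $w$ in $\mathcal N$. This happens for $\Op(n^{0.1})$ vertices $u\in\mathcal N$. Replacing $r^0$ by $r$ thus costs $\Op(n^{-0.4})$. Now \eqref{eq:star}, with a union bound over $i$ and $w$, proves \eqref{eq:approx}.

\step{Step 3: A dichotomy.}
Let $D_{ab}=\Lambda_{ab}-\Lambda$ and $\Delta=\max_{a\ne b}\|D_{ab}\|_\infty$. Use \eqref{eq:approx} with $k=2$. By Fubini's theorem and Markov's inequality, w.o.p.\ it holds for every two vertices, outside a fraction $1/n$ of the pairs of states. Integrating against $\chi$ gives, for all $a\ne b$ and all $s$,
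\[
\Lambda_{ab}(s)=\frac1n\sum_{w\ne a,b}\iint\chi(s,s',s'')\,e^{-\Lambda_{aw}(s')-\Lambda_{bw}(s'')}\,ds'ds''+\Op(n^{-1/20}).
\]
Let $D_a$ be the average of $D_{aw}$ over $w\ne a$, and let $\bar D$ be the average of the $D_a$. Taylor's formula gives
\[
D_{ab}=-T(D_a+D_b)+\Op(\Delta^2+n^{-1/20}).
\]
Averaging, we see that $(I+2T)\bar D$ and $(I+T)D_a+T\bar D$ are also $\Op(\Delta^2+n^{-1/20})$. By Lemma~\ref{lem:profile}(ii), $\Delta\prec\Delta^2+n^{-1/20}$. Hence, w.o.p.,
\begin{equation}\label{eq:dich}
\text{either}\quad\Delta\le\eta\quad\text{or}\quad\Delta\ge2\eta .
\end{equation}

\step{Step 4: Selecting the first alternative.}
Let $F=\psi(\Delta/\eta)$, where $\psi:[0,\infty)\to[0,1]$ is continuous, equals $1$ on $[0,1]$, and vanishes on $[2,\infty)$. For $\theta>0$, regard $F$ as a function of a uniform point of $\M_n(t)$. Resample one coordinate from its conditional law, and call the new configuration $\omega'$.

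Both $\omega$ and $\omega'$ have law $\P$. So w.o.p.\ both are sparse and satisfy \eqref{eq:dich}. For each $a$, at most $\ell\sqrt n+2$ of the functions $r_{aw}$ then change. Thus $\Delta$ changes by $\Op(\delta)=o(\eta)$, and $F(\omega)=F(\omega')$ w.o.p. By Lemma~\ref{lem:convex}, $\Var F=O(n^{-K})$ for every $K$. Since $F\in\{0,1\}$ w.o.p., the mean $\E F$ is within $O(n^{-K})$ of $0$ or $1$, uniformly in $\theta$.

For fixed $n$, this mean is continuous in $\theta\in[0,A\sqrt\ell]$. It equals $1$ at $\theta=0$, where $\Delta=0$. So it stays near $1$, and $\Delta\le\eta$ w.o.p.

Finally, apply \eqref{eq:approx} to each nonempty subset of $\{1,\dots,k\}$. W.o.p., the average over $w$ of any product of the $r_{v_iw}(s_i)$ is within $C\eta$ of the corresponding product of the $\rho(s_i)$. Expanding $\prod_i(r_{v_iw}(s_i)-\rho(s_i))$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:moments}]
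Let $V(H)$ be the set of non-isolated vertices of $H$, let $|H|$ be its number of edges, and put
\[
g(H)=3|V(H)|-|H|,\qquad c_*=\frac1{126}.
\]

\step{Step 1: An a priori bound.}
Fix $k$ and $D$. Suppose that $|U|\le\ell^4$ and that $H$ has an independent set of $k$ vertices whose degrees in $H$ lie in $[1,D]$. We claim that
\begin{equation}\label{eq:apriori}
|\mu(U,H)|\le C\eta^k ,
\end{equation}
where $C$ depends only on $k$, $D$ and $A$.

Let $U_0$ be $U$ without these $k$ vertices. By symmetry, we may average over their positions $w_1,\dots,w_k\in[n]\setminus U_0$. This gives
\[
|\mu(U,H)|\le Cn^{-k}\,\E\Big|\sum_{w_1,\dots,w_k}\prod_i\phi_i(w_i)\prod_{i<j}\big(1-b(w_i,w_j)\big)\Big| .
\]
Here $b(w,w')$ is the indicator that $w$ and $w'$ are equal or adjacent. The function $\phi_i(w)$ is the product of the factors $\tilde r$ at the $i$th vertex, placed at $w$, times the indicator that $w$ has no neighbor in $U_0$.

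By Lemma~\ref{lem:local} and sparsity, $|\sum_w\phi_i(w)|\le Cn\eta$ w.o.p. Expand the last product as a sum over graphs on $\{1,\dots,k\}$. An isolated vertex contributes at most $Cn\eta$. A component with $m\ge2$ vertices contributes at most $n(1+\ell\sqrt n)^{m-1}\le(n\eta)^m$. This proves \eqref{eq:apriori}.

Every graph has an independent set of size at least $\sum_v1/(1+\deg v)$ (the Caro--Wei bound). Also, $1/(1+i)\ge(6-i)/12$ for all integers $i\ge0$. So $V(H)$ contains an independent set of size at least $g(H)/6$. For fixed $U$ and $H$, it follows that
\begin{equation}\label{eq:apriori2}
\mu(U,H)=O\big(n^{-c_*g(H)}\big).
\end{equation}

\step{Step 2: An exact recursion.}
Let $e=ab\in H$ and $s=s_e$. Put $q=\Lambda(s)/n$ and $\chi_w=\chi(s,\omega_{aw},\omega_{bw})$. When $\one_U=1$, we have $r_e(s)=\prod_{w\notin U}\big((1-q)+(q-\chi_w)\big)$. Expanding and using symmetry, we obtain
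\begin{equation}\label{eq:rec}
\mu(U,H)=\sum_{j\ge0}P_jR_j-\rho(s)R_0,
\end{equation}
where
\[
P_j=n^{-j}\binom{n-|U|}{j}(1-q)^{n-|U|-j},\qquad
R_j=n^j\,\E\Big[\one_U\prod_{e'\in H-e}\tilde r_{e'}(s_{e'})\prod_{w\in Q}(q-\chi_w)\Big],
\]
and $Q$ is any set of $j$ vertices outside $U$. For large $n$ we have $0\le P_j\le1/j!$. For fixed $j$, we have $P_j\le C\rho(s)$, and $n(P_j-\rho(s)/j!)$ has an expansion. By domination,
\begin{equation}\label{eq:Rj}
|R_j|\le n^j(q+p^2)^j\le(32\theta^2)^j .
\end{equation}

Apply \eqref{eq:basic} to $R_j$ with $U'=U\cup Q$. For each $w\in Q$, choose one of the two terms $q$ and $-\chi_w$. The second choice requires $aw,bw\in J$. Let $X$ be the set of pairs in $J$ that are not required in this way, and let $x=|X|$. Each $w$ contributes a factor $\delta^2$, which cancels against $n^j$. A factor $\delta^x$ remains.

Say that $e'\in H-e$ is \emph{blocked} if its state $s_{e'}$ forms a violated triangle with two pairs of $\xi$. In that case $\tilde r_{e'}(s_{e'})$, evaluated at $\omega+\xi$, equals $-\rho(s_{e'})$. Otherwise it equals its value at $\omega$.

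Suppose that $w\in Q$ is not an endpoint of a pair in $X$. The pair $ab$ is vacant and is not in $H-e$. So the choice made at $w$ affects neither the admissibility of $\xi$ nor the blocked edges. By \eqref{eq:mf}, the two choices add up to
\begin{equation}\label{eq:cancel}
\Lambda(s)-\iint\chi\,r_{aw}r_{bw}=-\iint\chi\,\big(\tilde r_{aw}\,\rho+\rho\,\tilde r_{bw}+\tilde r_{aw}\tilde r_{bw}\big),
\end{equation}
in which every term has a centered factor at $w$. In all remaining factors, write $r=\rho+\tilde r$.

We conclude that $R_j$ is a finite sum of terms
\begin{equation}\label{eq:term}
\delta^x\int\Psi\;\mu(U',H')\,d\xi .
\end{equation}
The kernel $\Psi$ is, up to sign, a product of values of $\rho$ and $\Lambda$ and of indicators that do not depend on $n$ or $\theta$. The graph $H'$ consists of the unblocked edges of $H-e$ and some pairs of $J$. Hence $|H'|\le|H|-1+2j+x$.

Every vertex of $V(H)\cup Q$ lies in $V(H')$, except possibly $a$, $b$ and the endpoints of $X$. For vertices of $Q$, this follows from \eqref{eq:cancel}. For vertices of $V(H)$, it holds because any endpoint of a blocked edge, other than $a$ and $b$, is an endpoint of a pair in $X$. Therefore
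\begin{equation}\label{eq:grade}
g(H')\ge g(H)+j-5-7x .
\end{equation}

\step{Step 3: Truncating the series.}
We claim that, for all $K$ and $A$, there is a fixed $L$ such that
\begin{equation}\label{eq:tail}
\sum_{j>L}|P_jR_j|=O(n^{-K}).
\end{equation}
By \eqref{eq:Rj}, the terms with $j>\ell^3$ have a sum smaller than any power of $n$.

Let $L$ be a multiple of $4$, and let $L<j\le\ell^3$. There are at most $\ell^{7x}$ sets $X$ of size $x$. For a given $X$, the kernels in \eqref{eq:term} have total absolute integral at most $2^{|H|}(80\theta^2)^j(8\theta)^x$. Indeed, each $w\in Q$ produces at most five terms of mass at most $16\theta^2$, and each pair in $X$ produces two terms of mass at most $4\theta$.

If $x\le L/4$, then at least $L/2$ vertices of $Q$ are not endpoints of $X$. They are independent in $H'$ and have degree $1$ or $2$. So $|\mu(U',H')|\le C\eta^{L/2}$ by \eqref{eq:apriori}. If $x>L/4$, we use $|\mu|\le1$. These terms therefore sum to at most
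\[
Ce^{80\theta^2}\Big(\eta^{L/2}+(8\theta\delta\ell^7)^{L/4}\Big)\le Cn^{80A^2-L/42}.
\]
This proves \eqref{eq:tail}.

For $U=\{a,b\}$ and $H=\{e\}$, we have $\varrho(s)=\sum_jP_jR_j$. Theorem~\ref{thm:trunc}(c) now follows from \eqref{eq:Rj}, \eqref{eq:tail} and the bound $P_j\le C\rho(s)$.

\step{Step 4: Induction on the order.}
We prove by induction on $m$ that every $\mu(U,H)$ has an expansion to order $c_*(g(H)+m)$. The case $m=0$ is \eqref{eq:apriori2}, with zero coefficients.

Assume the claim for $m$, and fix $U$ and $H$. Call a quantity \emph{good} if it has an expansion to order $c_*(g(H)+m+1)$. By the induction hypothesis, a term of the form \eqref{eq:term} is good whenever
\begin{equation}\label{eq:good}
x/2+c_*\big(g(H')-g(H)\big)\ge c_* .
\end{equation}
It stays good after multiplication by any quantity that has an expansion.

First, apply \eqref{eq:basic} to $\mu(U,H)$ with $U'=U\cup\{w\}$. The term with $J=\emptyset$ is $\mu(U',H)$. The others have the form \eqref{eq:term} with $x=|J|\ge1$. Only endpoints of $J$ can be lost from $V(H)$, and at most $x$ of them lie in $U$. So $g(H')\ge g(H)-4x$, and
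\begin{equation}\label{eq:add}
\mu(U\cup\{w\},H)-\mu(U,H)\quad\text{is good.}
\end{equation}
Since $\mu(\emptyset,\emptyset)=1$, this settles the case in which $H$ has no edges.

Otherwise choose $e=ab\in H$ and use \eqref{eq:rec}. By \eqref{eq:tail}, only finitely many $j$ matter. The term $(P_0-\rho(s))R_0$ is good, because $R_0=\mu(U,H-e)$, $g(H-e)\ge g(H)-5$, and the prefactor is of order $\delta^2$. Every term with $x\ge1$ satisfies \eqref{eq:good}, by \eqref{eq:grade}.

It remains to consider $j\ge1$ and $x=0$. Here $H'$ is $H-e$ together with one or both of $aw$ and $bw$ for each $w\in Q$. If $a$ and $b$ both lie in $V(H')$, then $g(H')-g(H)\ge j+1$. If one of them does not, then all new edges go to the other, and $g(H')-g(H)=2(j-1)$.

So the only terms not yet known to be good have $j=1$ and replace an endpoint of $e$ that is a leaf of $H$ by the new vertex $w$. For these, symmetry gives $\mu(U',H')=\mu(U',H)$, with $s_e$ replaced by the integration variable. By \eqref{eq:cancel} and \eqref{eq:add}, each such term equals $-\rho\Gamma\mu(U,H)$ plus a good quantity. Here $\Gamma$ is the integral operator with kernel \eqref{eq:T}, acting on the variable $s_e$.

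Let $i\in\{0,1,2\}$ be the number of leaves of $H$ among $a$ and $b$. We have shown that
\[
(I+i\rho\Gamma)\,\mu(U,H)\quad\text{is good.}
\]
Since $T=\Gamma\rho$, we have $(I+i\rho\Gamma)^{-1}=I-i\rho(I+iT)^{-1}\Gamma$. By Lemma~\ref{lem:profile}, this operator is analytic in $\theta$ and has polynomially bounded norm. Hence $\mu(U,H)$ is good, and the induction is complete.
\end{proof}

\section{Proof of Theorems \ref{thm:vol} and \ref{thm:clt}}\label{sec:proofmain}

We apply Theorem~\ref{thm:trunc} with $\theta$ of order $\sqrt{\log n}$ and then remove the dependence on $\theta$.

\step{Step 1: The truncation error.}
We claim that, for every $K$, if $A$ is large enough and $A\sqrt\ell/4\le\theta\le A\sqrt\ell$, then
\begin{equation}\label{eq:truncerr}
0\le\log\Vol(\M_n)-\log\Vol(\M_n(t))=O(n^{-K}).
\end{equation}
The set $\{(t,d):0\le t\le1,\ d\in\M_n,\ \min_ed_e\ge1-t\}$ is convex. Marginals of log-concave functions are log-concave \citep{Prekopa}. So $t\mapsto\log\Vol(\M_n(t))$ is concave on $[0,1]$, and the difference in \eqref{eq:truncerr} is at most its left derivative at $t$.

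By a union bound, this derivative is at most $N$ times the supremum, near $1-t$, of the density of one distance in $\M_n(t)$. At a distance with state $s$, that density is $(1+3\theta\delta)\varrho(s)$. We may restrict to heights below $-\theta/2$. By Theorem~\ref{thm:trunc}(c) and Lemma~\ref{lem:profile}(i), the derivative is
\[
\Op\big(n^2e^{-c\theta^2/4}+n^{-K-1}\big).
\]
This proves \eqref{eq:truncerr}. It follows that the uniform laws on $\M_n$ and $\M_n(t)$ are at total variation distance $O(n^{-K})$.

\step{Step 2: Convergence of the coefficients.}
Let $u_n$ be either $n^{-3/2}\log\Vol(\M_n)$ or $n^{-3/2}\E Y_n$. Its analogue for $\M_n(t)$ has an expansion. In the first case this follows from \eqref{eq:VZ} and Theorem~\ref{thm:trunc}(a). In the second, it follows from Theorem~\ref{thm:trunc}(b), with $f$ the indicator of $\{-\}\times[0,\frac12)$. Denote the coefficients by $b_j(\theta)$.

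Fix $K$. By Step~1, for a large enough $A$,
\begin{equation}\label{eq:un}
u_n=\sum_{j=0}^Kb_j(\theta)\delta^j+O(\delta^{K+1/2})\qquad\text{whenever } A\sqrt\ell/4\le\theta\le A\sqrt\ell .
\end{equation}
Let $\theta$ be large, let $\theta'\in[\theta,2\theta]$, and put $n_0=\lceil\exp(9\theta^2/A^2)\rceil$. Then \eqref{eq:un} applies to both $\theta$ and $\theta'$ at each $n=i^2n_0$ with $1\le i\le K+1$. Subtract the two expansions and invert the Vandermonde matrix $(i^{-j})$. This gives
\[
b_j(\theta')-b_j(\theta)=O\big(n_0^{-(K+1/2-j)/2}\big),\qquad0\le j\le K.
\]
Summing over dyadic intervals shows that $b_j(\theta)$ has a limit $b_j(\infty)$, and that the same bound holds with $\theta'=\infty$. Now take $\theta=A\sqrt\ell/3$ in \eqref{eq:un}. We obtain
\[
u_n=\sum_{j=0}^Kb_j(\infty)\delta^j+O(\delta^{K+1/2}).
\]
Since $K$ is arbitrary, this proves \eqref{eq:vol} and the expansion of $\E Y_n$. The value of $m_0$ follows from Theorem~\ref{thm:trunc}(b) and dominated convergence.

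\step{Step 3: Computing $\kappa_0$ and $\kappa_1$.}
For the volume, \eqref{eq:VZ} gives $b_0=a_0-\frac32\theta$ and $b_1=a_1+\frac94\theta^2$. By \eqref{eq:mf2},
\[
\frac13\iiint\chi\,\rho\rho\rho=\iiint_{x+y+z<0}\rho^-(x)\rho^-(y)\rho^+(z)=-\int\rho^+\log\rho^+ .
\]
By Lemma~\ref{lem:profile}(i), $\int\rho-3\theta$ and $(\int\rho)^2-9\theta^2$ both tend to zero.

If $x+y+z<0$, $x\le y$ and $z\ge0$, then $x<0$, $|y|\le|x|$ and $z\le2|x|$. So the Gaussian bound in Lemma~\ref{lem:profile}(i) justifies dominated convergence in the triple integral above and in $\mathcal J_\theta$. The function $\det_3$ is continuous in Hilbert--Schmidt norm, and $I+T_\infty\ge\frac12$. The formulas in \eqref{eq:kappa} now follow from \eqref{eq:a0} and \eqref{eq:a1}.

By \eqref{eq:dZ}, we also have
\[
b_0'(\theta)=\frac1{2\theta}\int\rho-\frac32=\frac12\rho_\theta^-(-\theta).
\]
Since $\rho\le1$, equation \eqref{eq:mf2} gives $\rho^-_\theta(-\theta)\ge e^{-4\theta^2}$. Hence $\kappa_0\ge\frac12\int_0^\infty e^{-4\theta^2}d\theta=\sqrt\pi/8$. This completes the proof of Theorem~\ref{thm:vol}.

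\step{Step 4: The CLT.}
By scaling, we may assume that $|f^\pm|\le1$. Fix $k\ge2$ and take $\theta=A\sqrt\ell$. Since $|W_n|\le n^2$, Step~1 shows that, for large $A$, the $k$th cumulants of $W_n$ on $\M_n$ and on $\M_n(t)$ differ by $o(1)$.

On $\M_n(t)$, for large $n$, we have $W_n=\sum_ef_n(\omega_e)$. Here $f_n$ takes the value $f^\pm\big(y/(1+3\theta\delta)\big)$ at the state with sign $\pm$ and height $y$. The bounds in Theorem~\ref{thm:trunc}(b) are uniform in the test function. Therefore
\[
\cum_k(W_n)\prec n^{3/2},\qquad
n^{-3/2}\Var(W_n)=\tfrac12\langle f_n,(I+2T)^{-1}f_n\rangle+o(1).
\]
Dilations act continuously on $L^2$, and $\rho^-$ has a uniform Gaussian tail. So $\sqrt{\rho_\theta}\,f_n\to\sqrt{\rho_\infty}\,f$ in $L^2$. By Lemma~\ref{lem:profile}(iii), $n^{-3/2}\Var(W_n)\to\sigma_f^2$.

For $k\ge3$, we have $n^{-3k/4}\cum_k(W_n)\to0$. The method of cumulants gives \eqref{eq:clt}. \hfill$\square$

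\section{Proof of Lemma \ref{lem:profile}}\label{sec:profile}

In Steps 1 and 2, $\theta>0$ and $\rho$ is any bounded solution of \eqref{eq:mf}. We extend $\rho^\pm$ by zero outside their intervals. We write $X\lesssim Y$ if $X\le C(1+\theta)^CY$ for an absolute constant $C$.

\step{Step 1: Bounds on a solution.}
By \eqref{eq:mf2}, the functions $\rho^\pm$ are positive, nondecreasing and continuously differentiable on their intervals. Also $\rho^-(\theta)=\rho^+(2\theta)=1$. Their logarithmic derivatives are
\[
\alpha(x)=2\int\rho^-(y)\rho^+(-x-y)\,dy,\qquad\beta(z)=\int\rho^-(x)\rho^-(-x-z)\,dx ,
\]
and both are at most $4\theta$.

Let $\nu$ be the measure $\rho^-(x)\rho^-(y)\rho^+(z)\,dx\,dy$ on the plane $x+y+z=0$. Its $x$- and $y$-marginals have density $\frac12(\rho^-)'$, and its $z$-marginal has density $(\rho^+)'$. Comparing total masses gives $1-\rho^-(-\theta)=2(1-\rho^+(0))$. Hence $\rho^+\ge\frac12$. Next,
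\[
\int x(\rho^-)'\,dx+\int z(\rho^+)'\,dz=\int(x+y+z)\,d\nu=0 .
\]
Integration by parts gives the identity in (i).

Let $R(x)=\int_{-\theta}^x\rho^-$. Since $\frac12\le\rho^+\le1$, we have
\[
R(-x)\le\alpha(x)\le2R(-x).
\]
In particular, $\alpha\ge R(0)$ on $[-\theta,0]$. This implies $R(-x)\le R(0)e^{-R(0)x}$ for $x\ge0$. It follows that $-\log\rho^-(0)=\int_0^\theta\alpha\le2$. So $\rho^-\ge e^{-2}$ on $[0,\theta]$, and $\alpha(-x)\ge R(x)\ge e^{-2}x$ for $x\in[0,\theta]$. Integrating gives
\begin{equation}\label{eq:gauss}
\rho^-(-x)\le\exp(-e^{-2}x^2/2),\qquad0\le x\le\theta,
\end{equation}
which completes (i).

\step{Step 2: Coercivity.}
Let $\varphi=(a,b)\in L^2(\rho\,ds)$ and $\mathcal Q=\langle\varphi,(I+2T)\varphi\rangle$. Define $u$ and $w$ by
\[
\rho^-(x)u(x)=\int_{-\theta}^x\rho^-a,\qquad\rho^+(z)w(z)=\int_0^z\rho^+b .
\]
Then $a=u'+\alpha u$, $b=w'+\beta w$, and $u(-\theta)=w(0)=0$. Integrating out one variable in each triple integral, we get
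\[
\mathcal Q=\int\rho^-a^2+\int\rho^+b^2+2\int\big[a(x)u(y)+a(x)w(z)+a(y)w(z)\big]\,d\nu .
\]
Let $\tilde\nu$ be obtained from $\nu$ by replacing $\rho^-(x)\,dx$ with the Stieltjes measure $d\rho^-(x)$ on $[-\theta,\theta]$, including its atom at $-\theta$. Then $\tilde\nu\ge\alpha(x)\nu$. The $y$- and $z$-marginals of $\tilde\nu$ have densities $-\frac12\rho^-\alpha'$ and $-\rho^+\beta'$. Since $\alpha(\theta)=\beta(2\theta)=0$, integration by parts gives
\[
\frac12\int\rho^-a^2=\frac12\int\rho^-u'^2+\int u(y)^2d\tilde\nu,\qquad
\int\rho^+b^2=\int\rho^+w'^2+\int w(z)^2d\tilde\nu .
\]
Fubini's theorem gives $\int a(y)w(z)\,d\nu=\int u(y)w(z)\,d\tilde\nu$. For the other half of the first term of $\mathcal Q$, we use $\frac12\int\rho^-a^2=\int a(x)^2\alpha(x)^{-1}d\nu$.

Put $\Sigma=u(x)+u(y)+w(z)$. Completing the squares, we obtain
\begin{equation}\label{eq:squares}
\mathcal Q\ge\frac12\int\rho^-u'^2+\int\rho^+w'^2+\int\alpha(x)\Big(\Sigma+\frac{u'(x)}{\alpha(x)}\Big)^2d\nu .
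\end{equation}
Since $\int u'(x)^2\alpha(x)^{-1}d\nu=\frac12\int\rho^-u'^2$, it follows that $\int\alpha(x)\Sigma^2\,d\nu\le4\mathcal Q$.

Because $\rho^+\ge\frac12$ and $w(0)=0$, we have $\int\rho^+w^2\lesssim\mathcal Q$. The function $\rho^-$ is nondecreasing and is at least $e^{-2}$ on $[0,\theta]$. So the Cauchy--Schwarz inequality gives $\int\rho^-(u-u(0))^2\lesssim\mathcal Q$.

We next show that $u(0)^2\lesssim\mathcal Q$. For $\theta\le4$, this holds because $\rho^-$ is bounded below and $u(-\theta)=0$. For $\theta>4$, \eqref{eq:gauss} gives $\rho^-(-\theta)\le\frac12$, and hence
\[
\int\alpha(x)\,d\nu=\frac12\int\rho^-\alpha^2\ge\frac{(1-\rho^-(-\theta))^2}{4\theta}\ge\frac1{16\theta}.
\]
The preceding bounds show that both $\Sigma$ and $\Sigma-2u(0)$ have squared norm $\lesssim\mathcal Q$ in $L^2(\alpha(x)\nu)$. So $u(0)^2\lesssim\mathcal Q$ in this case too.

Altogether $\langle\varphi,\varphi\rangle\lesssim\mathcal Q$, which is the first claim in (ii). It also gives $I+T\ge\frac12$. The operator $T$ maps $L^2(\rho\,ds)$ to $C(S)$ with norm $\lesssim1$. The second claim in (ii) now follows from $(I+iT)^{-1}=I-iT(I+iT)^{-1}$ for $i=1,2$.

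\step{Step 3: Existence and uniqueness.}
Write \eqref{eq:mf} as $\Lambda-\iint\chi\,e^{-\Lambda}e^{-\Lambda}=0$ in $C(S)$. The left-hand side is analytic in $(\theta,\Lambda)$, since $\theta$ enters only through the factor $(2\theta)^2$ in $ds'ds''$. Its derivative in $\Lambda$ is $I+2T$. This is invertible at every solution, by Step~2 when $\theta>0$ and trivially when $\theta=0$.

For $\theta$ in a bounded interval, the solutions are uniformly bounded and uniformly Lipschitz, so they form a compact set. By the implicit function theorem, the number of solutions is finite and locally constant in $\theta$. It equals one at $\theta=0$, and hence for every $\theta$. The same theorem gives analyticity.

\step{Step 4: The limit $\theta\to\infty$.}
The double integral in \eqref{eq:mf} maps $C(S)$ analytically into $C^1(S)$. So for $\theta>0$, the function $\Lambda$ is jointly $C^1$ in $\theta$ and the height. Differentiate \eqref{eq:mf2} in $\theta$ at a fixed height. Only the endpoint $-\theta$ gives a boundary term, and we find
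\[
(I+2T)\,\partial_\theta\Lambda=2\rho^-(-\theta)\,\Gamma\big(\cdot,(-,0)\big).
\]
By (i) and (ii), $\|\partial_\theta\Lambda\|_\infty\lesssim e^{-c\theta^2}$. Hence $\Lambda$ converges, with an error $O(e^{-c\theta^2/2})$ that is uniform over the heights in the range of $\theta$. By \eqref{eq:gauss} and dominated convergence, the limit $\rho_\infty$ solves \eqref{eq:mf2}.

For two states of sign $-$ with heights $x$ and $y$, we have $\Gamma\le(-x-y)_+$. For states of signs $-$ and $+$ with heights $x$ and $z$, we have $\Gamma=R(-x-z)$. For two states of sign $+$, we have $\Gamma=0$. So by \eqref{eq:gauss}, the kernel $\sqrt\rho\,\Gamma\sqrt\rho$ at heights $y,y'$ is at most $Ce^{-c'(y^2+y'^2)}$, uniformly in $\theta$.

The kernels therefore converge in Hilbert--Schmidt norm, with error $O(e^{-c''\theta^2})$. For one sufficiently large $\theta$, this error is less than a quarter of the lower bound in (ii). Hence $I+2T_\infty$ is bounded below by a positive constant. \hfill$\square$

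\end{document}
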